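\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\sw}{\operatorname{sw}}
\newcommand{\SW}{\operatorname{SW}}

\title{Exotic $S^2\times S^2$ from two bielliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an exotic symplectic $S^2\times S^2$ and infinitely many irreducible nonsymplectic ones. The construction uses two copies of a bielliptic surface, one blow-up, one symplectic $3$-fold sum and two torus surgeries. Simple connectivity reduces to a short calculation with three generators and four relations.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be an oriented smooth $4$-manifold homeomorphic to $S^2\times S^2$. Its only characteristic classes of square $8$ are $\pm(2,2)$. Write $\sw(M)$ for the absolute value of the small-perturbation Seiberg--Witten invariant of either class. This is an invariant of the oriented diffeomorphism type \cite{Sz}. It vanishes for $S^2\times S^2$, which has positive scalar curvature.

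\begin{thm}\label{main}
There are irreducible oriented smooth $4$-manifolds $X_m$, $m\ge1$, homeomorphic to $S^2\times S^2$, with $\sw(X_m)=m$. The manifold $X_1$ is symplectic. For $m\ge2$, $X_m$ has no symplectic structure with either orientation. No $X_m$ is diffeomorphic to $S^2\times S^2$, and infinitely many of them are pairwise nondiffeomorphic.
\end{thm}

Here \emph{irreducible} means that in every connected sum decomposition one summand is homeomorphic to $S^4$. In the terminology of Akhmedov and Park, Theorem~\ref{main} shows that $S^2\times S^2$ has the $\infty$-property. This is the main statement of \cite{AP}.

\subsection*{Previous results}
The argument of \cite{AP} uses six torus surgeries on a surface bundle and a calculation with eight generators and nineteen relations. Baykur \cite{B1} recently showed that those manifolds are aspherical, as are the earlier candidates of Fintushel, Park and Stern \cite{FPS}. So that argument does not prove the statement, and \cite{B1} lists the existence of an exotic $S^2\times S^2$ as open. A claimed proof based on the construction of Lidman and Piccirillo \cite{LP} has been withdrawn \cite{W}.

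The smallest simply connected exotic manifolds of signature zero that we know of in the literature are Baykur's copies of $\#_3(S^2\times S^2)$ and $\#_3(\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2)$ \cite{B2}, which improve on earlier work of Baykur and Hamada. With no restriction on the signature, the smallest is the exotic $\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2$ of Akhmedov and Park \cite{AP2}.

\subsection*{What is new}
To our knowledge this is the first valid proof of Theorem~\ref{main}. It uses no result of \cite{AP} and no computer calculation.

The new step is the following. In an elliptic surface with a triple fibre, we blow up a regular fibre until it has the same area as the reduced triple fibre, and we glue these two tori to each other. An annulus between them closes up to a Lagrangian torus. One Luttinger surgery on this torus kills the meridians of the glued tori. The four relations that prove this can all be read off over a single arc in the base.

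The operations themselves are known. The $3$-fold sum is due to Symington \cite{Sy}; see also \cite{TMZ}, and see \cite{FS} for its use with small $4$-manifolds. Luttinger surgery is from \cite{Lu,ADK}, and the passage to an infinite family follows \cite{FPS}. Singular elliptic curves on bielliptic surfaces, of the kind used here, occur in work of Di Cerbo and Stover \cite{DS}. The other inputs are elementary symplectic topology, Freedman's classification \cite{Fr}, and the Seiberg--Witten results stated in Section~\ref{sec:sw}.

Paths are composed from left to right.

\section{A lemma about groups}

\begin{lem}\label{group}
Let $g,e,b$ be elements of a group. Write $x_n=g^nxg^{-n}$, and put $t=b_{-1}b^{-1}$ and $p=g^2b^{-1}g$. Suppose that
\begin{enumerate}
\item[(i)] $b$ commutes with $e$ and with $e_1$,
\item[(ii)] $tgt^{-1}=pe$,
\item[(iii)] $tbt^{-1}=pep^{-1}e_1^{-1}$.
\end{enumerate}
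Then $b=t=1$ and $e=g^{-2}$.
\end{lem}

\begin{proof}
By (i), $e_n$ commutes with $b_{n-1}$ and $b_n$. Hence $t$ commutes with $e$, and $pep^{-1}=g^2b^{-1}e_1bg^{-2}=e_3$. Now (ii) gives $te_1t^{-1}=e_3$. With $d=tbt^{-1}$ we therefore have
\begin{equation}\label{g1}
d=b_{-1}\,b\,b_{-1}^{-1}=e_3e_1^{-1},\qquad e_3=b_{-1}e_1b_{-1}^{-1}.
\end{equation}
Since $b$ commutes with $e_1$, conjugating by $t$ shows that $d$ commutes with $e_3$. So $d$ also commutes with $e_1=d^{-1}e_3$.

Equations \eqref{g1} give $b=e_1b_{-1}^{-1}e_1^{-1}b_{-1}$. Conjugate by $g^2$ and substitute $e_3=de_1$ to get
\begin{equation}\label{g2}
b_2=d\,b_1^{-1}d^{-1}b_1 .
\end{equation}
Thus $e_1$ commutes with $b_2$, as well as with $b$ and $b_1$. Conjugating \eqref{g2} by $g$ expresses $b_3$ in terms of $b_2$ and $d_1=bb_1b^{-1}$, so $e_1$ commutes with $b_3$. So does $e_3$. Hence $d$ commutes with $b_3$.

Finally, conjugating $b_{-1}=g^{-1}bg$ by $t$ gives $tb_{-1}t^{-1}=e^{-1}p^{-1}dpe$. The left side commutes with $e$, and $p=g^3b_{-1}^{-1}$, so
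\[
tb_{-1}t^{-1}=b_{-1}d_{-3}b_{-1}^{-1}.
\]
This says $d_{-3}=b^{-1}b_{-1}b$, that is, $d=b_3^{-1}b_2b_3$. As $d$ commutes with $b_3$, we get $d=b_2$. Then \eqref{g2} gives $d=1$. So $b=t=1$, and (ii) reads $g=g^3e$.
\end{proof}

\section{The $3$-fold sum}\label{sec:sum}

We need Symington's construction in a case where a manifold is glued to itself. We include the proof, which also fixes our description of the result.

Let $M$ be a closed symplectic $4$-manifold, possibly disconnected. Let $D\subset M$ be a closed immersed symplectic surface with exactly three double points. Call their six preimages in the normalization of $D$ the \emph{marks}. Suppose that Darboux charts identify neighbourhoods of the double points with neighbourhoods of $0$ in the three coordinate planes of $\CC^3$, so that the branches of $D$ become the axes. Each axis then occurs twice.

Suppose that the components of the normalization are matched in pairs by symplectomorphisms $F\to F'$. We require these to match the marks and, near the marks, to identify the two copies of an axis. Writing $\nu$ for the normal Euler number, assume that each pair satisfies
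\begin{equation}\label{triple}
\nu(F)+\nu(F')=-\#\{\text{marks on }F\}.
\end{equation}

\emph{Cut $M$ open} along $D$: replace each smooth point of $D$ by its circle of normal directions, and each double point by a torus. In standard symplectic neighbourhoods, use $\pi(\text{radius})^2$ as the normal coordinate. The result is a compact symplectic manifold with corners whose interior is $M\setminus D$. Over each $F$ it has a \emph{face}, which is a circle bundle away from the marks. On the face, the symplectic form restricts to the pullback of the area form of $F$.

\begin{lem}\label{sum}
The maps $F\to F'$ lift to identifications of the faces, reversing the circles, which produce a closed symplectic $4$-manifold. The three corners become a single torus. The lifts are prescribed near the marks and are otherwise arbitrary.
\end{lem}

\begin{proof}
Consider
\[
\bigl(\R^3/\R(1,1,1)\bigr)\times\{\alpha\in(\R/\Z)^3:\alpha_0+\alpha_1+\alpha_2=0\}
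\]
with coordinates $(r,\alpha)$ and symplectic form $\sum dr_j\wedge d\alpha_j$. Divide it into three sectors according to which $r_j$ is smallest. The sector where $r_2$ is smallest has action-angle coordinates $(r_0-r_2,\alpha_0,r_1-r_2,\alpha_1)$. It is therefore a coordinate plane of $\CC^3$ cut open along its axes, and so are the other two sectors. Use this model to glue the three corners.

Over the axis with angle $\alpha_0$, the two normal angles satisfy $\alpha_1+\alpha_2=-\alpha_0$, and similarly over the other axes. A circle-reversing lift of $F\to F'$ is the same as a unit section of the tensor product of the two normal bundles. The model prescribes this section near each mark, with index $-1$. By \eqref{triple} it extends over the rest of $F$.

Any extension preserves the $2$-forms on the faces. The symplectic neighbourhood theorem for hypersurfaces then gives collars in which the forms on the two sides fit together smoothly. We use its relative version, keeping the collars that the model provides near the corners.
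\end{proof}

In the same way we may keep product collars over any subsurface where both sides are symplectic products and the lift is a product map.

\section{The construction}

\subsection{A bielliptic surface with a nodal torus}
Let $\zeta=e^{2\pi i/3}$, $\OO=\Z[\zeta]$ and
\[
I=(1-\zeta)\OO=\{j+k\zeta: 3\mid j+k\},
\]
so that $(1-\zeta)I=3\OO$. Let $\Gamma$ be the group of isometries of $\CC^2$ generated by the lattice $\Lambda$ and the map $\sigma$, where
\[
\Lambda=\{(y,w)\in I\times I: y-w\in3\OO\},\qquad \sigma(y,w)=(y+1,\zeta w).
\]
The map $\sigma$ normalizes $\Lambda$, and $\sigma^3\in\Lambda$. Elements outside $\Lambda$ translate $y$ by an element of $\pm1+I$, so $\Gamma$ acts freely. Put
\[
T=\CC^2/\Lambda,\qquad Y=\CC^2/\Gamma .
\]
Translation in $y$ defines a surjection $\Gamma\to\OO$. Its kernel $0\times3\OO$ consists of the commutators of $\sigma$ with $\Lambda$. We thus identify $H_1(Y)=\OO$, with $[\sigma]=1$.

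Let $N\subset Y$ be the image of the line $y=w$. It is an immersed torus with trivial normal bundle, and the first homology of its normalization maps isomorphically to $I$. Its preimage in $T$ consists of the three tori
\[
N_n=\{y\equiv n+\zeta^{-n}w \bmod 3\OO\},\qquad n=0,1,2,
\]
which $\sigma$ permutes. The equation for $N_1\cap N_2$ is $(\zeta^2-\zeta)w\equiv1 \bmod 3\OO$. It has the single solution $w_0=(1+2\zeta)/3$ modulo $I$. So $N_1\cap N_2$ is the single point
\[
P=\bigl((4-\zeta)/3,\ w_0\bigr),
\]
which is not on $N_0$. Hence $N$ has exactly one singular point, a node.

The segment from $\sigma^{-1}P$ to $P$ in $\CC^2$ lies on the line $y=1+\zeta^{-1}w$. Its $w$-length is $1$, less than the length $\sqrt3$ of the shortest nonzero element of $I$. So it gives an embedded arc $\gamma'$ in the normalization of $N$, joining the two preimages of the node. In $Y$, this arc is a loop representing $\sigma$.

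Use the coordinates
\[
y=s+\theta\zeta\quad(s,\theta\in\R),\qquad z=w/w_0 .
\]
Since $|w_0|=1/\sqrt3$, the image in $Y$ of the region $|z|<3/2$ is
\begin{equation}\label{chart}
\bigl((\R/3\Z)^2\times\{|z|<3/2\}\bigr)\big/\,(s,\theta,z)\sim(s+1,\theta,\zeta z).
\end{equation}
It contains two disjoint tori of square zero,
\[
B=\{z=0\}=\R/\Z\times\R/3\Z,\qquad A_0=\{z=1\}=(\R/3\Z)^2 .
\]
Over a real point $z\in[0,1]$, the three sheets of $N$ have $(s,\theta)$-coordinates
\begin{equation}\label{sheets}
\Bigl(\frac z3,\ \frac{2z}3\Bigr),\qquad
\Bigl(1+\frac z3,\ -\frac z3\Bigr),\qquad
\Bigl(2-\frac{2z}3,\ -\frac z3\Bigr).
\end{equation}
Thus $N$ meets $B$ once, at $(0,0)$. It meets $A_0$ at $(\frac13,\frac23)$ and at the node $(\frac43,-\frac13)$. Let $\gamma$ be the arc in $N$ traced by the first sheet for $0\le z\le1$.

\subsection{The blow-up}
Give $Y$ the flat K\"ahler form $ds\wedge d\theta+c\,\frac i2dw\wedge d\bar w$, with $c$ large. Then $A_0$ has area $9$ and $B$ has area $3$. We blow up the node with weight $6$, as follows.

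The rectangle $-\frac14<s<2$, $-1<\theta<2$ in $A_0$ has area $27/4$. Inside it choose a closed disc $U$ of area greater than $6$, containing the node in its interior and missing $(\frac13,\frac23)$. Identify $U$ with a round disc centred at the node, by an area-preserving map that is complex affine near the node.

Let $\Delta$ be the disc of symplectic area $7$ about $z=1$. Its Euclidean radius tends to zero as $c\to\infty$. For large $c$, the surface $N$ therefore meets $U\times\Delta$ in just two complex lines through the centre, and $A_0$ is a third such line. The product $U\times\Delta$ contains the round ball of capacity $6$. Blow up this ball and call the result $\widehat Y$.

Let $A$ and $C$ be the proper transforms of $A_0$ and $N$. Then $A,B,C$ are embedded symplectic tori with
\[
A^2=-1,\qquad B^2=0,\qquad C^2=-2,\qquad \operatorname{area}A=\operatorname{area}B=3 .
\]
The torus $C$ meets each of $A$ and $B$ once, at the ends of $\gamma$. In topological arguments we identify $\widehat Y$ and these tori with the complex blow-up and its proper transforms, by a diffeomorphism that is the identity outside $U\times\Delta$.

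\subsection{The gluing}\label{sec:glue}
Take a second copy of $(Y,N)$, scaled so that $N$ has the same area as $C$. We apply Lemma~\ref{sum} to
\[
M=\widehat Y\sqcup Y,\qquad D=(A\cup B\cup C)\sqcup N,
\]
matching $B$ with $A$, and $C$ with the normalization of $N$. The first pair has one mark on each torus and Euler numbers $0,-1$. The second has two marks on each and Euler numbers $-2,0$. So \eqref{triple} holds.

To obtain the Darboux charts, we alter $C$ and $N$ in tiny neighbourhoods of the three double points. In unitary coordinates one branch is $v=0$ and the other is $u=kv$. Replace the latter by $u=k\rho(|v|)v$, where $\rho$ is nondecreasing, vanishes near $0$, and soon equals $1$. This graph is still symplectic, because $v\mapsto k\rho(|v|)v$ has nonnegative Jacobian.

We now specify the gluing maps. Near the marks they are the maps required in Section~\ref{sec:sum}.

\smallskip
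\emph{Gluing $B$ to $A$.} The strip $\Sigma=\{|s+\frac12|\le\frac14\}$ is an annulus in both tori. Take a diffeomorphism $B\to A$ that is the identity on $\Sigma$, takes the circle $\theta=-1$ to the circle $\theta=-1$, and takes mark to mark. Follow it by the Dehn twist in $2<s<\frac94$ that adds a positive $\theta$-circle to the positive $s$-circle. Call the result $f$. In terms of $H_1(Y)=\OO$,
\begin{equation}\label{fhom}
f_*(3\zeta)=3\zeta,\qquad f_*(1)=3+3\zeta .
\end{equation}

Define normal angles by $z=\varepsilon e^{2\pi i\varphi}$ along $B$, and by $z=1-\varepsilon e^{2\pi i\psi}$ along the part of $A$ outside $U$. By \eqref{chart}, the face over $B$ has coordinates $(s,\theta,\varphi)$, with $\varphi\in\R/\Z$ and
\begin{equation}\label{face}
(s,\theta,\varphi)\sim(s+1,\theta,\varphi+\tfrac13).
\end{equation}
In this face take the base point $*=(-\frac13,-1,0)$ and the following loops:
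\begin{itemize}
\item $e$ is the positive $\theta$-circle;
\item $b$ is the positive $\varphi$-circle, a meridian of $B$;
\item $g$ is the straight segment from $*$ to $(\frac23,-1,\frac13)\sim *$.
\end{itemize}
Choose the lift of $f$ so that $\psi=-\varphi$ over $\Sigma$, and so that $\psi$ has degree zero along the image of $g$. This is possible because we may rotate the fibres by any map $B\to S^1$ equal to $1$ near the mark, and such maps realize all of $H^1(B;\Z)$.

\smallskip
\emph{Gluing $C$ to $N$.} Define $\chi,\chi'\colon\OO\to\Z$ by
\[
\chi(j+k\zeta)=3j-2k,\qquad \chi'(j+k\zeta)=k .
\]
Their kernels are generated by $2+3\zeta$ and by $1$, respectively. Both are surjective on $I$, since $\chi(1+2\zeta)=\chi'(1-\zeta)=-1$. As $SL_2(\Z)$ is transitive on primitive vectors, there is an orientation-preserving diffeomorphism $f'$ from $C$ to the normalization of $N$ with $\chi'\circ f'_*=\chi$. After an isotopy, $f'(\gamma)=\gamma'$. Choose any lift of $f'$ allowed by Lemma~\ref{sum}.

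\smallskip
By Moser's theorem we can isotope $f$ and $f'$ to symplectomorphisms, keeping them fixed on $\Sigma$ and near the marks. We carry the lifts along. These isotopies do not affect the topology, so we ignore them when discussing homotopy classes. Let $X$ be the symplectic manifold given by Lemma~\ref{sum}, with product collars over $\Sigma$.

The faces and the corner torus have Euler characteristic zero. The complement of $A\cup B\cup C$ in $\widehat Y$ has Euler characteristic $1+2=3$, and that of $N$ in $Y$ has Euler characteristic $1$. So $X$ has Euler characteristic $4$.

\subsection{Two surgeries}
Recall Luttinger surgery \cite{Lu,ADK}. Let $\mu$ be a meridian of a Lagrangian torus, and let $\ell$ be the push-off of a primitive curve to a parallel Lagrangian torus. Remove a neighbourhood of the torus and reglue it so that $\ell\mu^{\pm1}$ bounds a disc. For either sign the result is symplectic, and the form is unchanged outside the neighbourhood.

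By \eqref{sheets}, the Lagrangian annuli
\[
\{s=s_0,\ \theta\in\R/3\Z,\ z\in[0,1]\},\qquad -\tfrac12\le s_0\le-\tfrac13,
\]
miss $C$. They also miss $U\times\Delta$. The gluing over $\Sigma$ joins the two ends of each annulus, so they close up to parallel Lagrangian tori in $X$. Let $L$ be the torus with $s_0=-\frac12$. Let $t$ be the loop based at $*$ given by $(s,\theta)=(-\frac13,-1)$, with $z$ running from $0$ to $1$. It is the push-off of a primitive curve on $L$.

By \eqref{face}, $L$ meets the face over $B$ in the $\theta$-circles over the points
\begin{equation}\label{punct}
(s,\varphi)=\bigl(n-\tfrac12,\ \tfrac n3+k\bigr),\qquad n,k\in\Z,
\end{equation}
all of which represent the same circle. In the $(s,\varphi)$-plane, the loop $g^{-1}bgb^{-1}$ bounds the parallelogram with vertices $(-\frac13,0)$, $(-\frac43,-\frac13)$, $(-\frac43,\frac23)$, $(-\frac13,1)$. This contains exactly one point of \eqref{punct}, namely $(-\frac12,0)$. So the loop is a meridian of $L$, joined to $*$ along the direction of the push-off.

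Let $X'$ be the symplectic manifold obtained by the Luttinger surgery on $L$ that imposes
\begin{equation}\label{lutt}
t=g^{-1}bgb^{-1}.
\end{equation}

Next choose a simple closed curve in $C\setminus\gamma$ on which $\chi$ equals $1$. Its preimage $R$ in the face over $C$ is a Lagrangian torus disjoint from $L$. Let $\lambda$ be a lift of a parallel curve to the same face. It lies on a parallel Lagrangian torus. Let $\mu_R$ be a meridian of $R$.

For $m\in\Z$, define $X_m$ to be the torus surgery on $R\subset X'$ that makes $\lambda\mu_R^m$ bound a disc. Then $X_1$ and $X_{-1}$ are symplectic. Torus surgery preserves the Euler characteristic and the signature.

\section{The fundamental group}

Put $G=\pi_1(X'\setminus R)$. By \eqref{lutt}, the loop $t$ is the element called $t$ in Lemma~\ref{group}.

\begin{lem}\label{relations}
The elements $g,e,b\in G$ satisfy the hypotheses of Lemma~\ref{group}.
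\end{lem}

\begin{proof}
(i) The part of the face over $B$ with $|s|<\frac12$, away from the mark, misses $L$. It is a product with the $\varphi$-circle, so $b$ commutes with every loop in it. It contains $e$. It also contains a representative of $e_1=geg^{-1}$: slide the $\theta$-circle back along $g$ from $s=\frac23$ to $s=\frac14$. This slide meets neither the mark nor the circles \eqref{punct}.

(ii) In the $(s,\varphi)$-plane, $p=g^2b^{-1}g$ is the polygonal path
\[
(-\tfrac13,0)\to(\tfrac53,\tfrac23)\to(\tfrac53,-\tfrac13)\to(\tfrac83,0).
\]
It passes at distance $\frac1{18}$ below each of the points $(\frac12,\frac13)$, $(\frac32,\frac23)$, $(\frac52,0)$ of \eqref{punct}. So it is homotopic to the path $\varphi=0$, pushed slightly down at $s=\frac52$. In other words, $p$ is the $s$-circle $\theta=-1$ in a fibre $z=\text{const}$, where $z$ is close to $0$ and just below the segment $[0,1]$.

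Now consider the image of $g$ in the face over $A$. It lies over the $s$-circle $\theta=-1$, with one $\theta$-circle inserted by the Dehn twist. It has $\psi$-degree zero. Its last portion lies over $\Sigma$, where $\psi=-\varphi$. So it crosses $s=\frac52$ at $\psi=\frac1{18}$, which again lies below $[0,1]$, and then $\psi$ decreases to $0$. Slide the inserted $\theta$-circle to the end of the loop. The image of $g$ becomes the $s$-circle followed by the $\theta$-circle, in a fibre with $z$ close to $1$ and just below $[0,1]$.

Move this fibre back towards $z=0$, staying just below $[0,1]$. The two circles miss $L$, and by \eqref{sheets} they miss $C$. Their base point follows $t$ backwards. Since the image of $g$ is identified with $g$ in $X$, this proves $tgt^{-1}=pe$.

(iii) In the same family of fibres, consider the counterclockwise boundary of the rectangle
\[
\tfrac23\le s\le\tfrac83,\qquad -1\le\theta\le2,
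\]
joined to $(-\frac13,-1)$ along $\theta=-1$. This loop misses $L$, and by \eqref{sheets} it misses $C$.

Near $z=0$ it represents $pep^{-1}e_1^{-1}$. The right side of the rectangle gives $pep^{-1}$, by the description of $p$ above. The left side gives $e_1^{-1}$, because the triangle between $g$ and the line $\varphi=0$ contains no point of \eqref{punct}.

Near $z=1$ the rectangle meets $C$ only in the two sheets that collide at the node. So the loop shrinks to a small positive circle about $y=y(P)$, on which we may assume $|z-1|\ll|y-y(P)|$. Use the chart
\[
u=y-y(P),\qquad v=(z-1)/u
\]
of the blow-up. Here $A=\{v=0\}$, and $C$ misses the region where $v$ is small. Along our circle $v$ is small and winds $-1$ times around $0$. Contracting $u$ to a constant turns the circle into a negative meridian of $A$. Its basing path lies in $-\frac13\le s<\frac52$, so this meridian slides to $(-\frac13,-1)$ without meeting $L$. There it is the image of $b$, because $\psi=-\varphi$. Hence $tbt^{-1}=pep^{-1}e_1^{-1}$.
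\end{proof}

\begin{prop}\label{pi1}
The group $G$ is infinite cyclic, generated by $\lambda$, and $\mu_R=1$ in $G$. Hence $\pi_1(X')=\Z$, and every $X_m$ is simply connected.
\end{prop}

\begin{proof}
Let $Z$ be the cut-open $\widehat Y$ with the annulus of $L$ removed, and let $Z'$ be the cut-open $Y$. Fix a point $o$ on the corner torus. It has two preimages in $Z$ and one in $Z'$.

Both glued faces stay connected when $L$ and $R$ are removed. So any loop in $X\setminus(L\cup R)$ can be deformed to cross the faces only at $o$. Filling in the surgery on $L$ adds no generators. Therefore $G$ is generated by the images of $\pi_1(Z)$ and $\pi_1(Z')$, together with one path in $Z$ joining the two preimages of $o$. For this path take a lift $\tilde\gamma$ of $\gamma$ to the face over $C$. It is also a loop in $Z'$ lifting $\gamma'$.

\emph{The image of $\pi_1(Z)$.} By Lemmas~\ref{group} and~\ref{relations}, $b=t=1$ and $e=g^{-2}$. So the meridians of $A$, $B$ and $L$ are trivial in $G$. So is $e_1e^{-1}$, which encircles the first sheet in \eqref{sheets} and is a meridian of $C$. Thus $\pi_1(Z)\to G$ factors through $\pi_1(\widehat Y)=\Gamma$.

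In $\Gamma$ we have $g=\sigma$, and both $e=(3\zeta,0)$ and $\sigma^3$ are central. The relation $e=g^{-2}$ therefore makes $\sigma$ central. So the image of $\pi_1(Z)$ is abelian, and is a quotient of $\OO/\Z(2+3\zeta)$. The map $\chi$ identifies the latter group with $\Z$. Hence the image is generated by $\lambda$.

\emph{The loop $\tilde\gamma$.} Let $\delta$ be the segment in $B$ from $(-\frac13,-1)$ to $(0,0)$. By the definition of $f$, the arc $f(\delta)$ is homotopic in $A$, relative to its ends, to the segment from $(-\frac13,-1)$ to $(\frac13,\frac23)$. So $\gamma$ is homotopic in $\widehat Y$ to $\delta^{-1}\cdot t\cdot f(\delta)$. Since all the meridians just considered are trivial, $\tilde\gamma$ is conjugate to $t$ in $G$. Thus $\tilde\gamma=1$.

\emph{The image of $\pi_1(Z')$.} The meridian of $N$ is identified with the inverse meridian of $C$, and $\tilde\gamma$ represents $\sigma^{\pm1}$ in the second copy of $Y$. So $\pi_1(Z')\to G$ factors through $\Gamma/\langle\!\langle\sigma\rangle\!\rangle$. This is a quotient of $\Lambda$, so it is abelian and equals $\OO/\Z$. It is generated by $\lambda$, since $\chi'(\lambda)=1$.

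We conclude that $\lambda$ generates $G$.

\emph{The order of $\lambda$.} Represent $\chi$ and $\chi'$ by maps $\widehat Y\to S^1$ and $Y\to S^1$ equal to $1$ on $\gamma$ and on $\gamma'$. The latter is possible because $\chi'(1)=0$. By \eqref{fhom} and the choice of $f'$, these maps induce the same homomorphisms on the tori that we identified. After a homotopy relative to $\gamma$ and $\gamma'$ they agree there, and so define a map $X\to S^1$.

This map has degree $1$ on $\lambda$. It has degree $0$ on all meridians and on $\tilde\gamma$, and hence on $t$. It therefore respects \eqref{lutt} and defines a homomorphism $G\to\Z$ with $\lambda\mapsto1$ and $\mu_R\mapsto0$. As $\lambda$ generates $G$, this is an isomorphism.
\end{proof}

\section{The homeomorphism type}

\begin{lem}\label{surface}
The complement $Y\setminus N$, and hence each $X_m$, contains a smoothly embedded closed oriented surface $S$ of genus $2$ with $S^2=-2$.
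\end{lem}

\begin{proof}
Put $x_n=\zeta^{-n}(y-\zeta^{-n}w)$ for $n=0,1,2$. Then $x_0+x_1+x_2=0$, and $(x_0,x_1)$ identifies $T$ with $(\CC/3\OO)^2$. The torus $N_n$ is a fibre of $x_n\colon T\to\CC/3\OO$. The linear part of $\sigma$ is
\[
(x_0,x_1,x_2)\mapsto\zeta^{-1}(x_2,x_0,x_1).
\]

Let $\widetilde S$ be a generic translate of the subtorus covered by the plane on which all $x_n$ are real. Each $x_n(\widetilde S)$ is a generically placed circle, so $\widetilde S$ misses every $N_n$. In $(\CC/3\OO)^2$, the torus $\widetilde S$ is a product of two circles in the direction $1$, and $\sigma\widetilde S$ is a product of two circles in the direction $\zeta^{-1}$. The product orientations correspond under $\sigma$, since a cyclic permutation preserves the orientation of the real plane.

In each factor the two circles meet once, with the same sign $\epsilon$. So $\widetilde S$ and $\sigma\widetilde S$ meet once, with sign $-\epsilon^2=-1$. The image of $\widetilde S$ in $Y$ is therefore an immersed torus with trivial normal bundle and one negative double point. Smoothing this point gives $S$.
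\end{proof}

Each $X_m$ is simply connected with Euler characteristic $4$, so $b_2(X_m)=2$. The manifold $X_1$ is symplectic and contains $S$, so it has signature zero. The same then holds for $X'$ and for every $X_m$.

The odd form $x^2-y^2$ does not represent $-2$. So the intersection form of $X_m$ is the hyperbolic plane, and $X_m$ is homeomorphic to $S^2\times S^2$ by Freedman's theorem \cite{Fr}.

The hyperbolic plane is indecomposable. So in any connected sum decomposition of $X_m$, one summand is simply connected with $b_2=0$, and hence homeomorphic to $S^4$. Thus $X_m$ is irreducible.

\section{Seiberg--Witten invariants}\label{sec:sw}

We use the following published results. In (a)--(c), $(M,\omega)$ is a closed symplectic $4$-manifold with canonical class $K$. We identify homology and cohomology by Poincar\'e duality.

\begin{enumerate}
\item[(a)] If $b^+(M)>1$, then $\SW_M(K)=\pm1$. Every class $k$ with $\SW_M(k)\ne0$ satisfies $|k\cdot\omega|\le K\cdot\omega$, with equality only for $k=\pm K$ (Taubes \cite{T1,T2}).

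\item[(b)] Let $M$ be homeomorphic to $S^2\times S^2$. Then $K^2=8$, so $K\cdot\omega\neq0$. If $K\cdot\omega>0$, then $\sw(M)=1$ (\cite{T1}; see \cite{Sz}). If $K\cdot\omega<0$, then $M$ is rational or ruled (Liu \cite{Liu}), and hence diffeomorphic to $S^2\times S^2$. In both cases $\sw(M)\le1$.

\item[(c)] If $b^+(M)=1$ and $F$ is a connected embedded surface with $F^2\ge0$ and $F\cdot\omega>0$, then $2\operatorname{genus}(F)-2\ge K\cdot F+F^2$ (Li and Liu \cite{LL}).

\item[(d)] The torus surgery formula of Morgan, Mrowka and Szab\'o \cite{MMS}, in the form used in \cite{FPS} for small-perturbation invariants. Let $K'$ be the canonical class of $X'$. Let $k_m$ be the class of the $\mathrm{spin}^c$ structure on $X_m$ that agrees with that of $K'$ away from the surgery. Then, with suitable homology orientations,
\[
\SW_{X_m}(k_m)=\SW_{X_0}(k_0)+m\sum_{i\in\Z}\SW_{X'}(K'+2i[R]).
\]
\end{enumerate}
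In (d), the class $k_m$ is unique because the core torus of the surgery is nullhomologous in $X_m$: its meridian has infinite order in the homology of its complement, by Proposition~\ref{pi1}. Also $k_m^2=K'^2=8$, so $\sw(X_m)=|\SW_{X_m}(k_m)|$.

\begin{proof}[Proof of Theorem~\ref{main}]
The manifold $X'$ has Euler characteristic $4$, signature $0$ and $b_1=1$. So $b^+(X')=2$. The class $[R]$ has infinite order, since its meridian is nullhomologous in the complement.

As $R$ is Lagrangian, every class $K'+2i[R]$ pairs with the symplectic form as $K'$ does. None of them equals $-K'$, since $K'^2=8$ and $R^2=0$. By (a), only $i=0$ contributes to the sum in (d), which is therefore $\pm1$. So there is an integer $n_0$ with
\[
\sw(X_m)=|n_0+m|\qquad\text{for all }m\in\Z .
\]
Both $X_1$ and $X_{-1}$ are symplectic, so (b) gives $|n_0+1|\le1$ and $|n_0-1|\le1$. Hence $n_0=0$, and $\sw(X_m)=m$ for $m\ge1$.

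In particular, no $X_m$ with $m\geq1$ is diffeomorphic to $S^2\times S^2$. A connected manifold has only two orientations, so each diffeomorphism type occurs at most twice among these $X_m$. Infinitely many of them are therefore pairwise nondiffeomorphic.

Let $m\ge2$. By (b), $X_m$ has no symplectic form inducing its given orientation. Suppose that $\omega$ is one inducing the opposite orientation. Then $K\cdot\omega>0$ by (b), because $X_m$ is not diffeomorphic to $S^2\times S^2$. In this orientation the surface of Lemma~\ref{surface} has $S^2=2$. Orient it so that $S\cdot\omega>0$. In the hyperbolic plane this forces $K=2[S]$, and (c) gives $2\ge4+2$, a contradiction.
\end{proof}

\end{document}
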